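# Convergence of the mixed finite element–finite volume scheme to weak solutions of the isentropic Navier–Stokes system for γ > (3+√5)/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feireisl and Lukáčová-Medviďová proved that Karper's Crouzeix–Raviart/upwind scheme generates dissipative measure-valued solutions of the three-dimensional isentropic Navier–Stokes system when $1<\gamma<2$. Convergence to weak solutions was known only for $\gamma>3$. We prove that the same scheme converges, up to subsequences, to a renormalized weak solution for every $\gamma>(3+\sqrt5)/4\approx1.309$, for an explicit range of its artificial diffusion exponent. This includes $\gamma=5/3$, $7/5$ and $4/3$. The densities converge strongly. We assume neither a bound on the numerical solutions nor the existence of a strong solution. For every $\gamma>1$ we also prove interior higher integrability of the discrete pressure.

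## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain and $T>0$. For a set $U$ write $U_T=(0,T)\times U$. We consider

$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\operatorname{div}\mathbb S(\nabla u),\qquad u|_{\partial\Omega}=0.$$

Here $p(\rho)=a\rho^\gamma$ and $\mathbb S(\nabla u)=\mu\nabla u+(\mu/3+\eta)(\operatorname{div}u) I$, with $a,\mu>0$, $\eta\ge0$ and $\gamma>1$. This $\mathbb S$ has the same divergence as the Newtonian stress. Put $P=p/(\gamma-1)$.

A **weak solution** with data $(\rho_0,u_0)$ is a pair $0\le\rho\in L^\infty(0,T;L^\gamma(\Omega))$, $u\in L^2(0,T;H^1_0(\Omega))$ with the following properties.

* After extension by zero,
$$\partial_tB(\rho)+\operatorname{div}(B(\rho)u)+(\rho B'(\rho)-B(\rho))\operatorname{div}u=0\tag{1.1}$$
holds against test functions in $C_c^\infty([0,T)\times\mathbb R^3)$, with initial value $B(\rho_0)$. Here $B\in C^1[0,\infty)$ is any function whose derivative is eventually constant.
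* The momentum equation holds against test functions in $C_c^\infty([0,T)\times\Omega)$, with initial value $\rho_0u_0$.
* For a.e. $t$,
$$\int_\Omega\big(\tfrac12\rho|u|^2+P(\rho)\big)(t)+\int_0^t\!\!\int_\Omega\mathbb S(\nabla u):\nabla u\le E_0:=\int_\Omega\big(\tfrac12\rho_0|u_0|^2+P(\rho_0)\big).$$

### 1.1 Previous results

Karper [K] proved convergence of a mixed scheme to weak solutions for $\gamma>3$. See [FKM, FKP] for the variant used here, again with $\gamma>3$.

For $1<\gamma<2$, Feireisl and Lukáčová-Medviďová [FL] proved that this variant generates a dissipative measure-valued solution. They deduced strong convergence when a strong solution exists. Later work treats other schemes and boundary conditions, and gives error estimates against strong solutions [GHMN, FLMS, KN, FLS].

To my knowledge, $\gamma>3$ has remained the best range for unconditional convergence of a scheme to weak solutions of the unsteady three-dimensional problem. Kwon and Novotný [KN, §1.1] single out lowering this threshold as an open problem. The range $\gamma>3/2$ is known for a stabilized scheme for the stationary problem [PS]. The recent result [FLSY], for heat-conducting fluids, assumes uniformly bounded numerical solutions.

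Weak solutions are known to exist for $\gamma>3/2$ [L, FNP]. Two recent preprints go lower. Hong, Peng and Zhu [HPZ] treat $\gamma>4/3$ on the torus and announce an extension to smooth bounded domains. Liu and Zhang [LZ] treat $\gamma>9/8$ on $\mathbb R^3$. Neither concerns a numerical scheme, and no result of either is assumed below.

### 1.2 The scheme

We use the scheme of [FL]. Let $\Omega_h$, $0<h\le1$, be polyhedral domains in a fixed ball, with conforming, shape-regular, quasi-uniform tetrahedral meshes of size $h$. For small $h$, any given compact subset of $\Omega$ lies in $\Omega_h$, and any given compact subset of $\mathbb R^3\setminus\overline\Omega$ misses $\overline\Omega_h$.

Let $Q_h$ be the space of piecewise constants. Let $V_h$ be the space of Crouzeix–Raviart vector fields with zero mean on boundary faces. Discrete functions are extended by zero. We write $\hat u$ for the cell mean and $\nabla_h$ for the cellwise gradient. If cells $K,L$ share a face $\sigma$, we write $L\sim K$ and $[r]=r_L-r_K$.

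As in [FL], we take the discrete Sobolev inequalities

$$\|r\|_6^2\le C\Big(h^{-1}\sum_{\sigma\text{ interior}}|\sigma|[r]^2+\|r\|_2^2\Big),\qquad \|u\|_6\le C\|\nabla_hu\|_2\qquad(r\in Q_h,\ u\in V_h)\tag{1.2}$$

to hold uniformly in $h$. This is standard for uniformly Lipschitz $\Omega_h$, in particular when $\Omega_h=\Omega$.

Fix $\alpha>0$. Given $u\in V_h$, let $v_{KL}$ be the mean over $\sigma$ of its normal component from $K$ to $L$. Put

$$w_\sigma=\max\{h^\alpha,|v_{KL}|\},\qquad w_{KL}=\tfrac12(w_\sigma+v_{KL})\ge0,$$

so that $w_{KL}+w_{LK}=w_\sigma$. The dissipative upwind flux is

$$\mathrm{Up}_{KL}[r]=\tfrac12(r_K+r_L)v_{KL}-\tfrac12w_\sigma[r]=w_{KL}r_K-w_{LK}r_L=v_{KL}r_K-w_{LK}[r].\tag{1.3}$$

Let $J[r]$ be the lowest-order Raviart–Thomas field with these normal components and with zero normal component on $\partial\Omega_h$. Its distributional divergence in $\mathbb R^3$ is the element of $Q_h$ with values $|K|^{-1}\sum_{L\sim K}|\sigma|\mathrm{Up}_{KL}[r]$. For vector-valued $r$ we apply $J$ row by row.

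The time step satisfies $ch\le\tau\le Ch$. For a sequence $(r^k)$ and $t=(k-1+s)\tau$ with $0<s\le1$, put

$$r(t)=r^k,\qquad r^-(t)=r^{k-1},\qquad \tilde r=sr+(1-s)r^-,\qquad D_tr=\partial_t\tilde r=(r-r^-)/\tau .$$

The piecewise constant interpolant in [FL] differs by a shift of one time step, which affects none of our conclusions.

Write $m_h=\rho_h\hat u_h$, $p_h=p(\rho_h)$ and $\mathbb S_h=\mathbb S(\nabla_hu_h)$. The scheme for $(\rho_h^k,u_h^k)\in Q_h\times V_h$ is

$$D_t\rho_h+\operatorname{div}J[\rho_h]=0,\tag{1.4}$$

$$\int(D_tm_h+\operatorname{div}J[m_h])\cdot\phi+\int(\mathbb S_h-p_hI):\nabla_h\phi=0\qquad\text{for all }\phi\in V_h.\tag{1.5}$$

It has solutions with $\rho_h>0$ in $\Omega_h$ whenever $\rho_h^0>0$ there (see [FL, §2.4] and [FKP]). We consider any such solutions.

We assume that $\rho_h^0\to\rho_0$ in $L^1(\mathbb R^3)$, that $m_h^0\to\rho_0u_0$ in $\mathcal D'(\Omega)$, and that the discrete initial energies tend to $E_0<\infty$. This includes the data of [FL] and allows vacuum in $\rho_0$.

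### 1.3 Results

Let $\gamma_*=(3+\sqrt5)/4$, and define the positive number

$$\alpha_*(\gamma)=\frac{8\gamma^2-12\gamma+2}{8\gamma-4\gamma^2-1}\quad\text{for }\gamma_*<\gamma<\tfrac32,\qquad \alpha_*(\gamma)=1\quad\text{for }\gamma\ge\tfrac32.$$

For example, $\alpha_*(5/3)=1$, $\alpha_*(7/5)=22/59$ and $\alpha_*(4/3)=2/23$.

**Theorem 1.** Let $\gamma>\gamma_*$ and $0<\alpha<\alpha_*(\gamma)$. Every sequence of numerical solutions with $h\to0$ has a subsequence that converges to a weak solution $(\rho,u)$ in the following sense. For all $1\le q<\gamma$ and $U\Subset\Omega$,

$$\rho_h\to\rho\ \text{ in }L^q(\Omega_T)\text{ and }L^\gamma(U_T),\qquad \sqrt{\rho_h}\,\hat u_h\to\sqrt\rho\,u\ \text{ in }L^2(U_T),$$

and $(u_h,\nabla_hu_h)\rightharpoonup(u,\nabla u)$ in $L^2(\Omega_T)$.

Thus the Young measure of [FL] is a Dirac mass away from vacuum, and its concentration remainder vanishes in $\Omega$. Part (a) of the next theorem holds on the whole parameter range of [FL].

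**Theorem 2.** Let $\gamma>1$ and $0<\alpha<2(\gamma-1)$, and put
$$\beta=\frac{\min\{1,\,2\gamma-2-\alpha\}}{2\gamma}.$$

**(a)** For every $U\Subset\Omega$, all small $h$ and all $\lambda\ge1$,
$$\iint_{U_T\cap\{\rho_h>\lambda\}}\rho_h^\gamma\le C\big(\lambda^{-1/4}+h^\beta\big).\tag{1.6}$$
Consequently, $\rho_h$ is bounded in $L^{\gamma+\theta}(U_T)$ for $0<\theta<\beta\gamma/3$.

**(b)** Suppose also that $\alpha<1$. If, along a sequence $h\to0$, the functions $\rho_h|\hat u_h|^2$ are equi-integrable on $U_T$ for every $U\Subset\Omega$, then the conclusion of Theorem 1 holds for that sequence.

For $1<\gamma\le\gamma_*$ I do not prove this equi-integrability, so convergence to weak solutions remains conditional there.

Theorem 1 also yields weak solutions in Lipschitz polyhedra for $\gamma_*<\gamma\le4/3$. I know of no earlier existence result for general large data in bounded three-dimensional domains in that range.

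### 1.4 Method and credit

For (1.6) we test the momentum equation with a barycentric transport field. This idea, together with the Jacobian and monotonicity arguments in Lemma 5, is due to [HPZ], building on [S, GJ]. We replace their prescribed target measure by a density ceiling, as in crowd-motion models [MRS], and impose it only inside a ball. The resulting field is compactly supported and vanishes off a set of small measure. This improves the tail exponent from $1/6$ in [HPZ] to $1/4$. A mollifier with a Harnack property makes the field usable in the discrete equations.

Numerical dissipation is bounded only in $L^1$, which obstructs the usual proof of Lions' effective viscous flux identity. We prove the identity with a space-time elliptic test function and Lipschitz truncation, in the spirit of the div–curl lemma of [CDM].

The final step is the oscillation argument of [L, FNP]. We write it in terms of variances, as is also done in [LZ].

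Constants $C,c$ are independent of $h$. In Sections 2, 4 and 5 we drop the index $h$ from the numerical solution.

## 2. Discrete estimates

We assume the hypotheses of Theorem 2(a). For a quantity defined on interior faces, write $\|f\|_q^q=h^3\sum_\sigma|f_\sigma|^q$.

Let $b\in C^2(0,\infty)$, set $b(0)=0$, and put $E_b(x|y)=b(x)-b(y)-b'(y)(x-y)$. Multiplying (1.4) by $b'(\rho_K)$ and using the last form of (1.3) gives

$$D_tb(\rho)+\operatorname{div}J[b(\rho)]+(\rho b'(\rho)-b(\rho))\operatorname{div}_hu+\mathfrak d^b=0,\tag{2.1}$$

where

$$\mathfrak d^b_K=\frac1\tau E_b(\rho_K^-|\rho_K)+\frac1{|K|}\sum_{L\sim K}|\sigma|w_{LK}E_b(\rho_L|\rho_K).$$

Test (1.5) with $u$ and (1.4) with $-|\hat u|^2/2$, and add the integral of (2.1) with $b=P$. This gives the usual energy identity

$$D_t\!\int\!\big(\tfrac12\rho|\hat u|^2+P(\rho)\big)+\int\!\Big(\mathbb S_h:\nabla_hu+\mathfrak d^P+\frac{\rho^-|\hat u-\hat u^-|^2}{2\tau}\Big)+\frac12\sum_K\sum_{L\sim K}|\sigma|w_{LK}\rho_L|[\hat u]|^2=0.\tag{2.2}$$

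We have $E_P(x|y)\ge c(x^{\gamma/2}-y^{\gamma/2})^2$. Indeed, by homogeneity one may take $y=1$, and the quotient has positive limits at $x=0,1,\infty$. Define

$$\begin{aligned}g(t)=1&+\|\nabla_hu\|_2^2+\frac1h\int\Big(\big(\rho^{\gamma/2}-(\rho^-)^{\gamma/2}\big)^2+\rho^-|\hat u-\hat u^-|^2\Big)\\&+\sum_\sigma|\sigma|w_\sigma\Big([\rho^{\gamma/2}]^2+\min(\rho_K,\rho_L)|[\hat u]|^2\Big).\end{aligned}$$

This function is constant on each time step. With $z=\sqrt\rho\,\hat u$, identity (2.2) yields

$$\sup_t\big(\|\rho\|_\gamma+\|z\|_2\big)+\int_0^Tg\,dt+\iint\mathfrak d^P\le C.\tag{2.3}$$

The consistency errors are controlled by the piecewise constant functions

$$\xi_K=h\sqrt{\rho_K}\,|\nabla_hu|+\sum_{L\sim K}w_\sigma|[\sqrt\rho]|,\qquad \zeta=\sqrt{\rho^-}\,|\hat u-\hat u^-|+|\sqrt\rho-\sqrt{\rho^-}|\,|\hat u|.$$

**Lemma 3.** $\|\xi\|_2+\|\zeta\|_2\le Ch^\beta g$.

*Proof.* Apply (1.2) to $\rho^{\gamma/2}$, use $w_\sigma\ge h^\alpha$, and then use the inverse inequality:

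$$\|\rho\|_{3\gamma}^\gamma\le Ch^{-1-\alpha}g,\qquad\|\rho\|_\infty^\gamma\le Ch^{-2-\alpha}g.\tag{2.4}$$

Since $g\ge1$, this gives $h\|\sqrt\rho\,\nabla_hu\|_2\le Ch^{1-(2+\alpha)/(2\gamma)}g\le Ch^\beta g$. The first term of $\zeta$ has $L^2$ norm at most $(hg)^{1/2}\le h^\beta g$.

The inequality $|x-y|^\gamma\le|x^\gamma-y^\gamma|$ for $x,y\ge0$ gives

$$\|\sqrt\rho-\sqrt{\rho^-}\|_{2\gamma}+\|w^{1/(2\gamma)}[\sqrt\rho]\|_{2\gamma}\le C(hg)^{1/(2\gamma)}.\tag{2.5}$$

Let $q=2\gamma/(\gamma-1)$, so that $\frac1q+\frac1{2\gamma}=\frac12$. By (1.2) and the inverse inequality,

$$\|\hat u\|_q+\|1+w\|_q\le Ch^{-(3-2\gamma)_+/(2\gamma)}g^{1/2}.$$

Now use Hölder's inequality and $w^{1-1/(2\gamma)}\le1+w$. The two remaining terms have $L^2$ norm at most $Ch^{\min\{1,2\gamma-2\}/(2\gamma)}g\le Ch^\beta g$. ∎

For $r\in Q_h$ define $\mathcal E[r]\in Q_h$ by
$$\mathcal E[r]_K=h|r_K||\nabla_hu|+\sum_{L\sim K}w_\sigma|[r]|.$$
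By (1.3), the normal components of $J[r]-r_K\hat u_K$ on all four faces of $K$ are bounded by $C\mathcal E[r]_K$. Shape regularity then gives

$$|J[r]-r\hat u|+h|\operatorname{div}J[r]|\le C\mathcal E[r].\tag{2.6}$$

Let $\rho^*_K$ be the maximum of $\rho$ over $K$ and its neighbours. Directly from the definitions,

$$\mathcal E[\rho]\le2\sqrt{\rho^*}\,\xi,\qquad|m-m^-|\le(\sqrt\rho+\sqrt{\rho^-})\,\zeta,\qquad|z-z^-|\le\zeta.\tag{2.7}$$

**Lemma 4.** There is a matrix field $e_h$ such that, on each time step,

$$\partial_t\tilde m+\operatorname{div}\big(z\otimes z+p_hI-\mathbb S_h+e_h\big)=0\quad\text{in }\mathcal D'(\Omega_h),\tag{2.8}$$

and

$$\|\mathcal E[\rho]\|_1+\|\rho-\rho^-\|_1+\|m-m^-\|_1+\|e_h\|_1\le Ch^\beta g.\tag{2.9}$$

*Proof.* The first three bounds follow from (2.5), (2.7) and Lemma 3.

Next we bound $\mathcal E[m]$. We have $h|m||\nabla_hu|\le|z|\xi$. On a face, label the cells so that $\rho_K\ge\rho_L$. Then

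$$w_\sigma|[m]|\le2|z_K|\xi_K+w_\sigma\rho_L|[\hat u]|.$$

Since $w_\sigma\le1+|\hat u_L|+Ch|\nabla_hu|_L$, we have $\|w\rho_L\|_1\le C(1+\|\xi\|_2)\le Cg$. By Cauchy–Schwarz, $\|w\rho_L[\hat u]\|_1\le C(hg)^{1/2}g^{1/2}$. Hence $\|\mathcal E[m]\|_1\le Ch^\beta g$.

Let $\phi\in C_c^\infty(\Omega_h;\mathbb R^3)$, and let $\Pi\phi\in V_h$ have the same face means as $\phi$. If $x_K$ is the centroid of $K$, then

$$\int_K\nabla\Pi\phi=\int_K\nabla\phi,\qquad\int_K(\Pi\phi-\phi)=\frac13\int_K\big((x-x_K)\cdot\nabla\big)\phi.$$

Both identities follow from the divergence theorem. For the second, apply it to $(x-x_K)\phi_i$. The boundary term is $3|K|/4$ times the sum of the four face means of $\phi_i$, which equals $3\int_K\Pi\phi_i$.

Testing (1.5) with $\Pi\phi$ therefore gives (2.8), with

$$e_h=J[m]-m\otimes\hat u-\tfrac13\big(D_tm+\operatorname{div}J[m]\big)\otimes(x-x_K)\quad\text{on }K.$$

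By (2.6) and $\tau\ge ch$, we have $|e_h|\le C(\mathcal E[m]+|m-m^-|)$. ∎

## 3. A transport field that moves only a small set

**Lemma 5.** Fix an open ball $O\subset\mathbb R^3$ and numbers $\Lambda\ge2$, $\mathsf M>0$. To each density $R\ge0$ on $\mathbb R^3$ with mass $\mathsf M$ and finite second moment, one can associate a Lipschitz gradient field $Y=Y_R$ with the following properties.

**(i)** $0\le\nabla Y\le\Lambda I$ a.e. There is an open set $A\subset O$ with $|A|\le\mathsf M/\Lambda$ such that $Y(x)=x$ outside $A$. Moreover, $|Y(x)-x|\le9(\mathsf M/\Lambda)^{1/3}$ everywhere.

**(ii)** $\operatorname{div}Y\ge\Lambda$ a.e. on $\{R>\Lambda^4\}\cap Y^{-1}(O)$.

**(iii)** Let $X,X'$ be maps on one measure space, with image measures $R\,dx$ and $R'dx$. Then, in $L^2$ of that space,
$$\|Y_R(X)-Y_{R'}(X')\|^2\le\Lambda\,\big(X-X',\,Y_R(X)-Y_{R'}(X')\big).$$

*Proof.* **Construction.** Call a measure $\pi=R(x)\,dx\,\pi_x(dy)$, with probability measures $\pi_x$, *admissible* if its second marginal $\pi^{(2)}$ has finite second moment and satisfies $\pi^{(2)}\le\Lambda\,dy$ on $O$. There is no ceiling outside $O$. Put $y_\pi(x)=\int y\,\pi_x(dy)$, and minimize

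$$(\Lambda-1)\int|y-x|^2d\pi+\int|y_\pi(x)-x|^2R\,dx$$

over the nonempty convex set of admissible plans.

A minimizing sequence has bounded second moments, so a subsequence converges narrowly. Its limit is admissible because $O$ is open. Along this subsequence the barycentres converge weakly in $L^2(R\,dx)$. By lower semicontinuity, a minimizer $\pi$ exists.

Set $Z(x)=(\Lambda x-y_\pi(x))/(\Lambda-1)$. Differentiate the cost along the segment from $\pi$ to another admissible plan $\pi'$, and complete the square. This gives

$$\int|y-Z(x)|^2d\pi\le\int|y-Z(x)|^2d\pi'.\tag{3.1}$$

Introduce the unused capacity and an enlarged plan:

$$\mathfrak s=\big(\Lambda\,dy-\pi^{(2)}\big)\big|_O+\mathbf 1_{\mathbb R^3\setminus O}\,e^{-|y|}dy,\qquad\Gamma=(Z(x),y)_\#\pi+(\mathrm{id},\mathrm{id})_\#\mathfrak s.$$

The plan $\Gamma$ is optimal for the quadratic cost between its marginals. To see this, let $\Gamma'$ have the same marginals. Multiply $\Gamma'$ by the density of $Z_\#(R\,dx)$ with respect to $Z_\#(R\,dx)+\mathfrak s$, taken in the first variable. We obtain a plan $\Gamma''\le\Gamma'$ with first marginal $Z_\#(R\,dx)$ and with second marginal at most $\Lambda\,dy$ on $O$. Disintegrating $\Gamma''$ and setting $\pi'_x=\Gamma''_{Z(x)}$ gives an admissible plan. By (3.1), $\Gamma''$ already costs at least as much as $\Gamma$.

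The support of a quadratic optimal plan lies in the graph of $\partial G$ for some proper lower semicontinuous convex function $G$ [V, Ch. 2]. Hence $y\in\partial G(Z(x))$ for $\pi$-a.e. $(x,y)$, and $x\in\partial G(x)$ for every $x\in\operatorname{supp}\mathfrak s$.

Subdifferentials are closed and convex, so $y_\pi(x)\in\partial G(Z(x))$. Therefore, $R\,dx$-a.e.,

$$Z(x)=\big((\Lambda-1)I+\partial G\big)^{-1}(\Lambda x).$$

Use this formula to define $Z$ everywhere, and put $Y(x)=\Lambda x-(\Lambda-1)Z(x)$. Then $Y=y_\pi$ holds $R\,dx$-a.e.

**Proof of (i).** A proximal map is the 1-Lipschitz gradient of a convex function. Thus $Z$ is a gradient with $0\le\nabla Z\le\frac\Lambda{\Lambda-1}I$, and so $0\le\nabla Y\le\Lambda I$.

On $\operatorname{supp}\mathfrak s$ we have $Z(x)=Y(x)=x$. Its complement $A$ lies in $O$, and $\Lambda|A|=\pi^{(2)}(A)\le\mathsf M$.

Let $\ell=(\mathsf M/\Lambda)^{1/3}$, and write $Y(x)-x=|Y(x)-x|\,n$ with $|n|=1$. The ball of radius $\ell$ about $x+2\ell n$ has volume larger than $|A|$, so it contains a point $x'\notin A$. Monotonicity gives $(Y(x)-x')\cdot(x-x')\ge0$. Hence
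$$\ell\,|Y(x)-x|\le(Y(x)-x)\cdot(x'-x)\le|x-x'|^2\le9\ell^2.$$

**Proof of (ii).** Let $N$ be a Borel null set containing every point at which $\partial G$ has more than one element. For $R\,dx$-a.e. $x\notin Z^{-1}(N)$ we have $\pi_x=\delta_{Y(x)}$. So every compact set $E\subset Y^{-1}(O)\setminus Z^{-1}(N)$ satisfies

$$\int_ER\le\pi^{(2)}(Y(E))\le\Lambda|Y(E)|\le\Lambda^4|E|.$$

Thus almost every point of $\{R>\Lambda^4\}\cap Y^{-1}(O)$ lies in $Z^{-1}(N)$. By the area formula, $\det\nabla Z=0$ a.e. on $Z^{-1}(N)$. At such points $\Lambda$ is an eigenvalue of the nonnegative matrix $\nabla Y$.

**Proof of (iii).** Let $\pi',Z',Y'$ be the objects associated with $R'$. Drawing $y$ from $\pi'_{X'}$ and pairing it with $X$ gives an admissible plan for $R$. By (3.1),

$$\int|y|^2d\pi-2\big(Z(X),Y(X)\big)\le\int|y|^2d\pi'-2\big(Z(X),Y'(X')\big).$$

Adding the symmetric inequality gives $\big(Z(X)-Z'(X'),\,Y(X)-Y'(X')\big)\ge0$. Now substitute $(\Lambda-1)Z=\Lambda\,\mathrm{id}-Y$, and likewise for $Z'$. ∎

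## 4. Proof of Theorem 2(a)

By a finite covering, we may assume that $U\Subset O\Subset\Omega$ are balls. Increasing $T$ by less than $\tau$, we may assume that it is a whole number of time steps. As before, $s\in(0,1]$ denotes the position of $t$ within its step.

**Step 1: smoothing.** Let $\omega(x)=c_0h^{-3}(1+|x|^2/h^2)^{-3}$, normalized to have integral one. Its values at points a distance $O(h)$ apart are comparable. Hence

$$\omega*\rho^*\le C\,\omega*\rho,\qquad r\le C\,\omega*r\quad\text{for }0\le r\in Q_h.\tag{4.1}$$

Define

$$R=\omega*\tilde\rho,\qquad M=\omega*\tilde m,\qquad W=M/R,\qquad V=(\omega*J[\rho])/R.$$

By (1.4), $\partial_tR+\operatorname{div}(RV)=0$ in $\mathbb R^3$. The density $R(t)$ has finite second moment and constant mass $\mathsf M\le C$.

For fixed $h$, the function $\tilde\rho$ is bounded below on $\Omega_h$ by a positive number, and $|\nabla^j\omega|\le C_jh^{-j}\omega$. So on each time step, $V$ and $W$ are smooth and bounded, with bounded derivatives.

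Write $\|f\|_R^2=\int R|f|^2$. Cauchy–Schwarz gives the matrix inequality

$$RW\otimes W\le\omega*\big(s\,z\otimes z+(1-s)\,z^-\otimes z^-\big).\tag{4.2}$$

In particular, $\|W\|_R\le C$. By (2.6) and (2.7),

$$|J[\rho]-\tilde m|\le C\big(\rho^*+(1-s)\rho^-\big)^{1/2}(\xi+\zeta).$$

By (4.1), $\omega*(\rho^*+(1-s)\rho^-)\le CR/s$. Cauchy–Schwarz therefore gives $R|V-W|^2\le Cs^{-1}\,\omega*(\xi+\zeta)^2$. By Lemma 3,

$$\delta(t):=\|V-W\|_R\le Cs^{-1/2}h^\beta g.\tag{4.3}$$

**Step 2: the test field.** Let $\phi(t,x)=Y_{R(t)}(x)-x$. Take $\Lambda$ so large that $Y_{R(t)}(U)\subset O$. By Lemma 5(i), the required lower bound on $\Lambda$ is independent of $h$ and $t$.

The field $\phi$ vanishes outside $A\subset O$. Since $\int\operatorname{div}\phi=0$, we have $\int_A\operatorname{div}Y=3|A|$. Also $|\nabla Y|^2\le\Lambda\operatorname{div}Y$, so $\int_A|\nabla Y|^2\le3\mathsf M$. Consequently

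$$|\phi|\le C,\qquad-I\le\nabla\phi\le\Lambda I,\qquad\|\nabla\phi\|_2\le C.\tag{4.4}$$

**Step 3: the time derivative.** Put $\mathcal I(t)=\int M\cdot\phi$, so that $|\mathcal I|\le C$. Let $X_t$ be the flow of $V$. It carries $R(0)\,dx$ to $R(t)\,dx$. In the Hilbert space $L^2(R(0)\,dx)$, set

$$\mathcal W=W(t,X_t),\qquad\mathcal Y=Y_{R(t)}(X_t).$$

Then $\mathcal I=(\mathcal W,\mathcal Y-X)$ and $\|\mathcal W-\dot X\|=\delta$.

By Lemma 5(iii), $\mathcal Y$ is Lipschitz in time, and $\|\dot{\mathcal Y}\|^2\le\Lambda(\dot X,\dot{\mathcal Y})$ a.e. Equivalently, $\|\dot{\mathcal Y}-\frac\Lambda2\dot X\|\le\frac\Lambda2\|\dot X\|$. It follows that

$$(\mathcal W,\dot{\mathcal Y})\ge\tfrac\Lambda2\big((\mathcal W,\dot X)-\|\mathcal W\|\|\dot X\|\big)\ge-\Lambda\|\mathcal W\|\delta.$$

Also $|(\mathcal W,\dot X)|\le C(1+\delta)$. The continuity equation for $R$ gives

$$(\dot{\mathcal W},\mathcal Y-X)=\int R(\partial_tW+V\cdot\nabla W)\cdot\phi=\int\partial_tM\cdot\phi-\int RW\otimes V:\nabla\phi.$$

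Replacing $V$ by $W$ in the last integral costs at most $C\Lambda\delta$. So $\mathcal I$ is Lipschitz, and for a.e. $t$,

$$\mathcal I'\ge\int\partial_tM\cdot\phi-\int RW\otimes W:\nabla\phi-C-C\Lambda\delta.\tag{4.5}$$

**Step 4: the momentum equation.** Choose $\chi\in C_c^\infty(\Omega)$ equal to one near $\overline O$, and test (2.8) with $\chi\,(\omega*\phi)$.

The decay of $\omega$ gives $\|(1-\chi)(\omega*\phi)\|_{W^{1,\infty}}\le Ch^3$. Moreover $\|\partial_t\tilde m\|_1\le C/h$, and the tensor in (2.8) has $L^1$ norm at most $Cg$. Hence

$$\int\partial_tM\cdot\phi\ge\int\omega*\big(z\otimes z+p_hI-\mathbb S_h+e_h\big):\nabla\phi-Cg.$$

Insert this in (4.5). Using (4.4), we estimate the terms as follows.

* The viscous term is at least $-Cg$. The term containing $e_h$ is at least $-C\Lambda h^\beta g$.
* Replacing $z\otimes z$ by $s\,z\otimes z+(1-s)z^-\otimes z^-$ costs at most $C\Lambda\|\zeta\|_2\le C\Lambda h^\beta g$. After this replacement, the convective terms combine into the difference of the two sides of (4.2). That matrix is nonnegative and bounded in $L^1$. Since $\nabla\phi\ge-I$, it contributes at least $-C$.
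* By Lemma 5(ii), the pressure term is at least $\Lambda\int_{U\cap\{R>\Lambda^4\}}\omega*p_h-C$.

By (4.1), $\omega*p_h\ge c\rho^\gamma$, and $R\ge c\rho$ when $s\ge1/2$. Together with (4.3), this gives

$$\mathcal I'(t)\ge c\Lambda\,\mathbf 1_{\{s\ge1/2\}}\int_{U\cap\{\rho>C_1\Lambda^4\}}\rho^\gamma-Cg-C\Lambda h^\beta s^{-1/2}g.$$

Both $\rho$ and $g$ are constant in time on each step, and $\int_0^1s^{-1/2}ds=2$. Integrating in time, we obtain

$$\iint_{U_T\cap\{\rho>C_1\Lambda^4\}}\rho^\gamma\le C(\Lambda^{-1}+h^\beta).$$

This is (1.6) for large $\lambda$. For bounded $\lambda$, (1.6) follows from (2.3).

Finally, (2.3) gives $\rho\le Ch^{-3/\gamma}$. So the left side of (1.6) vanishes unless $h^\beta\le C\lambda^{-\beta\gamma/3}$. Since $\beta\gamma/3\le1/6$, it is therefore at most $C\lambda^{-\beta\gamma/3}$ for all $\lambda\ge1$. Multiplying by $\lambda^{\theta-1}$ and integrating over $\lambda\ge1$ gives the $L^{\gamma+\theta}$ bound. ∎

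## 5. The kinetic energy does not concentrate

**Proposition 6.** Under the hypotheses of Theorem 1, we have $\alpha<\min\{1,2(\gamma-1)\}$. Moreover, along any sequence $h\to0$, the functions $\rho|\hat u|^2$ are equi-integrable on $U_T$ for every $U\Subset\Omega$.

*Proof.* For $\gamma\le3/2$, the condition $\alpha<\alpha_*$ is equivalent to

$$\varkappa:=\frac{2\gamma-2-\alpha}{2\gamma}\Big(\gamma-\frac12\Big)-(1+\alpha)\Big(\frac32-\gamma\Big)>0.$$

It implies $\alpha<2\gamma-2\le1$, and then $\beta=(2\gamma-2-\alpha)/(2\gamma)$. For $\gamma>3/2$ the first assertion is clear.

Put $k_\lambda(t)=\|\rho\mathbf 1_{\{\rho>\lambda\}}\|_{L^{3/2}(U)}$. We claim that

$$\lim_{\lambda\to\infty}\limsup_{h\to0}\int_0^Tk_\lambda\,dt=0.\tag{5.1}$$

For $\gamma>3/2$ this follows from (2.3). For $\gamma\le3/2$, split $\rho=\rho'+\rho''$ on $U_T$, where $\rho'=\rho\mathbf 1_{\{\rho\le h^{-4\beta}\}}$.

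By (1.6), $\iint_{\{\rho'>\lambda\}}(\rho')^\gamma\le C\lambda^{-1/4}$ for all $\lambda\ge1$. Since $\gamma>5/4$, the function $\rho'$ is bounded in $L^q(U_T)$ for some $q>3/2$.

Again by (1.6), $\iint(\rho'')^\gamma\le Ch^\beta$. Interpolation and (2.4) give

$$\int_0^T\|\rho''\|_{3/2}^\gamma\le\Big(\int_0^T\|\rho''\|_\gamma^\gamma\Big)^{\gamma-\frac12}\Big(\int_0^T\|\rho\|_{3\gamma}^\gamma\Big)^{\frac32-\gamma}\le Ch^\varkappa\to0.$$

This proves (5.1).

Since $\|\hat u\|_6^2\le Cg$ and $\|z\|_2\le C$, we have

$$\int_{U\cap\{\rho>\lambda\}}\rho|\hat u|^2\le C\min\{1,k_\lambda g\}\le C(k_\lambda g)^{1/2},$$

$$\int_{\{\rho\le\lambda,\ |\hat u|>N\}}\rho|\hat u|^2\le C\min\{1,\lambda N^{-4}g^3\}\le C\lambda^{1/3}N^{-4/3}g.$$

Choose first $\lambda$ and then $N$ large. By (5.1), (2.3) and Cauchy–Schwarz, both time integrals are then arbitrarily small for small $h$. On the remaining set, $\rho|\hat u|^2\le\lambda N^2$. ∎

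Theorem 1 follows from Proposition 6 and Theorem 2(b), which we now prove.

## 6. Proof of Theorem 2(b)

We restore the index $h$. We use two elementary facts. First,

$$\Big|\int\psi\,\nabla_hu_h+u_h\otimes\nabla\psi\Big|\le Ch\|\nabla_hu_h\|_2\|\nabla\psi\|_2\qquad(\psi\in H^1(\mathbb R^3)).\tag{6.1}$$

To see this, integrate by parts on each cell, subtract the face means of $u_h$ and of $\psi$, and use the trace and Poincaré inequalities. Second, the total variation of $r\in Q_h$ in $\Omega_h$ is $\sum_\sigma|\sigma||[r]|$. So for $U\Subset\Omega$ and small $|y|$ and $h$,

$$\|r(\cdot+y)-r\|_{L^1(U)}\le C|y|h^{-1}\|[r]\|_1.\tag{6.2}$$

Pass to a subsequence along which $(\rho_h,\hat u_h,\operatorname{div}_hu_h)$ generates a Young measure $\nu_{t,x}$ [B]. Denote its variables by $(r,v,d)$ and its averages by $\langle\cdot\rangle$. Equi-integrable compositions converge weakly in $L^1$ to their averages. By (2.3), $\langle r^\gamma+r|v|^2+|v|^2+d^2\rangle$ is integrable. Outside $\Omega_T$, the measure is a.e. the Dirac mass at zero.

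Set $\rho=\langle r\rangle$ and $u=\langle v\rangle$. We have $u_h-\hat u_h\to0$ in $L^2$. By (6.1), $\nabla_hu_h\rightharpoonup\nabla u$ in $L^2((0,T)\times\mathbb R^3)$. Since $u$ vanishes outside the Lipschitz domain $\Omega$, it belongs to $L^2(0,T;H^1_0(\Omega))$. Also $\operatorname{div}u=\langle d\rangle$.

Below, $\kappa_\ell$ is an even, compactly supported mollifier in $x$ at scale $\ell$.

### Step 1: the velocity does not oscillate away from vacuum

Let $f_h$ be $\tilde\rho_h$ or a component of $\tilde m_h$. It is bounded in $L^\infty(0,T;L^q)$ for some $q>1$. Locally in $\Omega$, its time derivative is the divergence of a field bounded in $L^1$. So for fixed $\ell$, the sequence $\kappa_\ell*f_h$ is locally precompact in $L^1$.

Let $G$ be bounded and Lipschitz, and let $\chi\in C_c^\infty(\Omega_T)$. We have $\|[\hat u_h]\|_1\le Chg^{1/2}$. By (6.2), mollifying $\chi G(\hat u_h)$ changes it by at most $C\ell^{1/q'}$ in $L^{q'}$, uniformly in $h$. Letting $h\to0$ and then $\ell\to0$, and using (2.9), we obtain

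$$\langle rG(v)\rangle=\rho\langle G(v)\rangle,\qquad\langle rv\,G(v)\rangle=\langle rv\rangle\langle G(v)\rangle.$$

Let $G$ run through truncations of the coordinates of $v$. We get $\langle rv\rangle=\rho u$ and $\langle r|v|^2\rangle=\rho|u|^2$. Hence

$$\langle r|v-u|^2\rangle=0.\tag{6.3}$$

### Step 2: the stress

Put $\Sigma_h=p_hI-\mathbb S_h$. By Theorem 2(a), there is an exponent $4<q_0<\infty$ such that $\Sigma_h$ is bounded in $L^{q_0'}(U_T)$ for all $U\Subset\Omega$.

**Claim.** Suppose the fields $\phi_h$ are supported in a fixed compact subset of $\Omega_T$ and converge weakly to zero in $W^{1,2q_0}(\mathbb R^4)$. Then

$$\iint\Sigma_h:\nabla\phi_h\to0.\tag{6.4}$$

Note that $\phi_h\to0$ uniformly. Suppose first that the $\phi_h$ are uniformly Lipschitz in $(t,x)$. Fix $u^\circ\in C_c^\infty(\mathbb R^4;\mathbb R^3)$. Test (2.8) with $\phi_h$ and (1.4) with $u^\circ\cdot\phi_h$, and subtract. By (2.6) and (2.9),

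$$\iint\Sigma_h:\nabla\phi_h=-\iint\rho_h(\hat u_h-u^\circ)\cdot(\partial_t\phi_h+\hat u_h\cdot\nabla\phi_h)+o(1).$$

Use Cauchy–Schwarz, equi-integrability of the kinetic energy, and (6.3). The upper limit of the absolute value is at most $C(\iint\rho|u-u^\circ|^2)^{1/2}$, with $C$ independent of $u^\circ$. This can be made arbitrarily small, because smooth fields are dense in $L^2(\rho\,dx\,dt)$.

In the general case we use Lipschitz truncation [AF]. For each $N\ge1$ there are $CN$-Lipschitz maps $\phi_h^N$ that equal $\phi_h$ outside a set $E_h$ with $|E_h|\le CN^{-2q_0}$. Clip their components at $\pm\|\phi_h\|_\infty$, and multiply by a fixed cutoff in $C_c^\infty(\Omega_T)$ equal to one on the supports of the $\phi_h$. These operations preserve the stated properties, and the first case now applies to $\phi_h^N$. Moreover,

$$\|\nabla(\phi_h-\phi_h^N)\|_{q_0}\le C|E_h|^{1/(2q_0)}+CN|E_h|^{1/q_0}\le C/N.$$

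Letting $h\to0$ and then $N\to\infty$ proves (6.4).

### Step 3: the effective viscous flux

Let $\mathcal B$ be the class of $b\in C^2[0,\infty)$ such that $b(0)=0$, $0\le b'\le1$, $b'$ is constant near zero, and $b'$ vanishes near infinity. Fix $b\in\mathcal B$ and write $b_h=b(\rho_h)$.

We have $\mathcal E[b_h]\le\mathcal E[\rho_h]$, and $J[b_h]$ is bounded in $L^2$ by (1.3). So (2.6), (2.9) and (6.3) give

$$\tilde b_h-b_h\to0\ \text{ in }L^q\ (q<\infty),\qquad J[b_h]\rightharpoonup\langle b\rangle u\ \text{ in }L^2.\tag{6.5}$$

Comparing $E_b$ with $E_P$ and using (2.3), we also have

$$\iint|\mathfrak d^b_h|\le C\sup_{r>0}\frac{|b''(r)|}{P''(r)}<\infty.\tag{6.6}$$

Put $\mu_0=4\mu/3+\eta$. We shall prove that, with covariances taken under $\nu_{t,x}$,

$$\operatorname{Cov}(p(r),b(r))=\mu_0\operatorname{Cov}(d,b(r))\quad\text{a.e.}\tag{6.7}$$

Fix $\chi\in C_c^\infty(\Omega_T)$ and let $c_h=\chi(\tilde b_h-\langle b\rangle)$. These functions are uniformly bounded and converge weakly to zero. Subtract from (2.1) its distributional limit and multiply by $\chi$. This gives

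$$\partial_tc_h=\operatorname{div}G_h+f_h,$$

where all terms are supported in $\operatorname{supp}\chi$, the fields $G_h$ are bounded in $L^2$, and the $f_h$ are bounded measures converging weakly to zero. The embedding of $W^{1,5}(\mathbb R^4)$ into continuous functions is locally compact. Hence $f_h\to0$ in $W^{-1,5/4}(\mathbb R^4)$.

For $0<\epsilon<1$ define, on $\mathbb R^4$,

$$\mathcal L_\epsilon=\Delta+\epsilon^2\partial_t^2-1,\qquad\psi_h=\mathcal L_\epsilon^{-1}c_h.$$

Let $D_1,D_2\in\{1,\partial_{x_1},\partial_{x_2},\partial_{x_3},\epsilon\partial_t\}$. By rescaling time and applying Mikhlin's theorem, $D_1D_2\mathcal L_\epsilon^{-1}$ is bounded on $L^q$ for $1<q<\infty$, uniformly in $\epsilon$. In particular, for fixed $\epsilon$, we have $\psi_h\rightharpoonup0$ in every such $W^{2,q}(\mathbb R^4)$, and $\psi_h\to0$ in $C^1_{\rm loc}$.

The identity
$$\epsilon^2\partial_t^2\psi_h=\epsilon\,(\epsilon\partial_t)\operatorname{div}\mathcal L_\epsilon^{-1}G_h+\epsilon^2\partial_t\mathcal L_\epsilon^{-1}f_h$$
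shows that $\limsup_h\|\epsilon^2\partial_t^2\psi_h\|_{5/4}\le C\epsilon$. Interpolating with the uniform bound in $L^{2q_0}$ gives

$$\lim_{\epsilon\to0}\limsup_{h\to0}\|\epsilon^2\partial_t^2\psi_h\|_{q_0}=0.\tag{6.8}$$

For fixed $\epsilon$, apply (6.4) to $\chi\nabla\psi_h$. Since $\nabla\psi_h\to0$ locally uniformly,

$$\iint\chi\,\Sigma_h:\nabla^2\psi_h\to0.\tag{6.9}$$

Next we show that, for fixed $\epsilon$,

$$\iint\chi\,\nabla_hu_h:(\nabla^2\psi_h-\Delta\psi_h\,I)\to0.\tag{6.10}$$

This is where $\alpha<1$ is used. Put $\beta_1=(1-\alpha)/(2\gamma)>0$ and $\ell=h^{1-\beta_1/2}$. By (2.5) and $w_\sigma\ge h^\alpha$,

$$\|[b_h]\|_1\le\|[\rho_h]\|_1\le C\|[\sqrt{\rho_h}]\|_{2\gamma}\le Ch^{\beta_1}g.$$

By (6.2) and (6.5), $\|c_h-\kappa_\ell*c_h\|_{L^1}\le Ch^{\beta_1/2}+o(1)$. This difference is bounded, so it also tends to zero in $L^2$. We may therefore replace $\psi_h$ in (6.10) by $\psi_h^\ell=\kappa_\ell*\psi_h$.

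The matrix $H_h=\nabla^2\psi_h^\ell-\Delta\psi_h^\ell\,I$ is divergence free, and $\|\nabla(\chi H_h)\|_{L^2}\le C/\ell$. By (6.1),

$$\iint\chi\,\nabla_hu_h:H_h=-\iint u_h\cdot H_h\nabla\chi+O(h/\ell).$$

Apply (6.1) once more to move one derivative off $\psi_h^\ell$. The right side is then bounded by $C\sup_{\operatorname{supp}\chi}|\nabla\psi_h^\ell|+Ch/\ell$, which tends to zero. This proves (6.10).

Let $F_h=p_h-\mu_0\operatorname{div}_hu_h$. By (6.9) and (6.10), $\iint\chi F_h\Delta\psi_h\to0$. Now
$$\Delta\psi_h=c_h+\psi_h-\epsilon^2\partial_t^2\psi_h,$$
and $F_h$ is locally bounded in $L^{q_0'}$. Letting $h\to0$ and then $\epsilon\to0$, (6.8) gives $\iint\chi F_hc_h\to0$. In other words,

$$\iint\chi^2\operatorname{Cov}\big(p(r)-\mu_0d,\,b(r)\big)=0.$$

Since $\chi$ is arbitrary, (6.7) follows.

### Step 4: the limit density is renormalized

For $b\in\mathcal B$ we have $(r_1^\gamma-r_2^\gamma)(b(r_1)-b(r_2))\ge|b(r_1)-b(r_2)|^{\gamma+1}$. Integrate this against $\nu\otimes\nu$. Jensen's inequality and (6.7) give

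$$c(\operatorname{Var}b)^{(\gamma+1)/2}\le\operatorname{Cov}(d,b)\le\langle d^2\rangle^{1/2}(\operatorname{Var}b)^{1/2}.\tag{6.11}$$

Thus $\operatorname{Var}b\le\mathcal V:=C\langle d^2\rangle^{1/\gamma}$. The function $\mathcal V$ is integrable and does not depend on $b$.

Choose a concave $T_1\in\mathcal B$ with $T_1(r)=r$ on $[0,1]$, and let $T_k(r)=kT_1(r/k)$. Taking $b=T_k$ and using Fatou's lemma, we also get $\operatorname{Var}r\le\mathcal V$.

Let $\vartheta_k=\langle T_k\rangle$. To include the initial condition, extend the densities to $t<0$ by their initial values, and extend velocities, fluxes and sources by zero. By (2.1), (6.5) and (6.6),

$$\partial_t\vartheta_k+\operatorname{div}(\vartheta_ku)=j_k-\mathfrak d_k\quad\text{in }\mathcal D'((-\infty,T)\times\mathbb R^3),\qquad j_k=\big\langle(T_k-rT_k')\,d\big\rangle .$$

Here $\mathfrak d_k$ is a measure of total variation at most $C\sup|T_k''|/P''\le Ck^{1-\gamma}$.

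Let $B\in C^1[0,\infty)$ with $B'=0$ on $[N,\infty)$. Mollify the last equation in $x$ and in $t$, and multiply by $B'$ of the mollified function. Remove first the time mollification and then the space mollification. The DiPerna–Lions lemma [DL] gives
$$\kappa_\ell*\operatorname{div}(\vartheta_ku)-\operatorname{div}\big((\kappa_\ell*\vartheta_k)u\big)\to0\quad\text{in }L^1_{\rm loc},$$
because $\vartheta_k$ is bounded and $u\in L^2(H^1)$. We conclude that

$$\partial_tB(\vartheta_k)+\operatorname{div}(B(\vartheta_k)u)+\big(\vartheta_kB'(\vartheta_k)-B(\vartheta_k)\big)\operatorname{div}u-B'(\vartheta_k)j_k$$

is a measure of total variation at most $C\|B'\|_\infty k^{1-\gamma}$.

As $k\to\infty$, we have $\vartheta_k\to\rho$ a.e. Since $0\le T_k-rT_k'\le T_k\mathbf 1_{\{r>k\}}$,

$$|B'(\vartheta_k)j_k|\le C\,\mathbf 1_{\{\vartheta_k\le N\}}\big\langle T_k^2\mathbf 1_{\{r>k\}}\big\rangle^{1/2}\langle d^2\rangle^{1/2}.$$

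The right side tends to zero a.e., because $\langle r^2\rangle<\infty$ a.e. It is dominated by the integrable function $C(N^2+\mathcal V)^{1/2}\langle d^2\rangle^{1/2}$. So (1.1) holds for this $B$, with its initial condition.

The case $B(r)=r$ follows directly from (1.4), (2.6), (2.9) and (6.3). By linearity, (1.1) holds whenever $B'$ is eventually constant.

### Step 5: strong convergence of the density

Choose $b_n\in\mathcal B$ with $b_n'\in C_c^\infty(0,\infty)$ and $b_n'\uparrow1$ on $(0,\infty)$. Define $B_n$ by $B_n(0)=B_n'(0)=0$ and $B_n''(r)=b_n'(r)/r$. Then $B_n$ is convex and eventually affine, and $rB_n'-B_n=b_n$.

Integrate (2.1) for $B_n$, use $\mathfrak d^{B_n}\ge0$, and pass to the limit. Compare the result with (1.1) for $B_n$. For a.e. $t$,

$$\int\langle B_n\rangle(t)+\int_0^t\!\!\int\langle b_nd\rangle\le\int B_n(\rho_0)=\int B_n(\rho)(t)+\int_0^t\!\!\int b_n(\rho)\operatorname{div}u.$$

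By (6.11), $\langle b_nd\rangle\ge\langle b_n\rangle\operatorname{div}u$. Therefore

$$\int\big(\langle B_n\rangle-B_n(\rho)\big)(t)\le\iint|b_n(\rho)-\langle b_n\rangle|\,|\operatorname{div}u|.$$

The right side tends to zero by dominated convergence, since $b_n(r)\uparrow r$ and $|b_n(\rho)-\langle b_n\rangle|\le\langle|r-\rho|\rangle\le\mathcal V^{1/2}$.

By Jensen's inequality, the integrand on the left is nonnegative. It is also nondecreasing in $n$, because $B_{n+1}-B_n$ is convex. So it vanishes for every $n$; that is, $\langle E_{B_n}(r|\rho)\rangle=0$.

If $r\ne\rho$, then $E_{B_n}(r|\rho)>0$ for large $n$. Hence $r=\rho$ holds $\nu$-almost surely, and $\rho_h\to\rho$ in measure.

### Step 6: conclusion

By (6.3), we also have $\sqrt{\rho_h}\,\hat u_h\to\sqrt\rho\,u$ in measure. Vitali's theorem now gives all the strong convergences in Theorem 1, using (2.3), Theorem 2(a) and the equi-integrability of the kinetic energy.

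These convergences and (2.9) allow us to pass to the limit in (2.8) against any test function in $C_c^\infty([0,T)\times\Omega)$. This gives the momentum equation with its initial condition. Equation (1.1) was proved in Step 4. The energy inequality follows from (2.2), Fatou's lemma and weak lower semicontinuity of the viscous dissipation.

This proves Theorem 2(b), and with it Theorem 1. ∎
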